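# Strong XOR Lemmas and Direct Products for Quantum Communication via Interpolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We measure quantum protocols with norms obtained by complex interpolation, and use these norms to prove a strong XOR lemma and a strong direct product theorem. If a Boolean function requires $C$ qubits of communication, then protocols with $Cn/\mathrm{polylog}(Cn)$ qubits have advantage $2^{-\Omega(n)}$ for the xor of $n$ copies. If a relation requires $C$ qubits, then such protocols solve all $n$ copies with probability $2^{-\Omega(n)}$. The results allow arbitrary entanglement, input distributions, output lengths and numbers of rounds.

## 1. Introduction

Two players are handed $n$ unrelated instances of a problem, and far less than $n$ times the communication that one instance needs. They can solve a few instances and guess the rest, which works with exponentially small probability. Is there a better strategy? We prove that quantum players have none, up to logarithmic factors in the communication.

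Results of this kind turn mild hardness into extreme hardness. The special cases known for quantum communication have led to communication–space tradeoffs [KSW07] and to cryptography that tolerates leakage [JK21b].

Alice holds $x\in\mathcal X$ and Bob holds $y\in\mathcal Y$. They share public coins and an arbitrary entangled state. They exchange qubits in an order determined by the public coins, and Bob produces the output. For a function $f:\mathcal X\times\mathcal Y\to\{\pm1\}$, a relation $\mathsf R\subseteq\mathcal X\times\mathcal Y\times\mathcal Z$ and an input distribution $\mu$, define
$$\mathsf{adv}_\mu(C,f)=\sup_\pi \mathbb E[\pi(x,y)f(x,y)],\qquad \mathsf{suc}_\mu(C,\mathsf R)=\sup_\pi\Pr[(x,y,\pi(x,y))\in\mathsf R],$$
where $\pi$ ranges over protocols with at most $C$ qubits. The function may be undefined outside the support of $\mu$. Let $f^{\oplus n}=\prod_i f(x_i,y_i)$, and let $\mathsf R^n$ be the task of solving all $n$ instances of $\mathsf R$.

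**Theorem 1.** *There is a universal constant $c$ such that for every $\gamma>0$ there is a $\kappa>0$ with the following property. If $C\ge1/\kappa$ and $\mathsf{adv}_\mu(C,f)\le1-\gamma$, then for every $n$,*
$$\mathsf{adv}_{\mu^n}\Big(\frac{\kappa Cn}{\log^c(Cn)},f^{\oplus n}\Big)\le2^{-\kappa n}.$$

**Theorem 2.** *With the same constants, if $C\ge1/\kappa$ and $\mathsf{suc}_\mu(C,\mathsf R)\le1-\gamma$, then for every $n$,*
$$\mathsf{suc}_{\mu^n}\Big(\frac{\kappa Cn}{\log^c(Cn)},\mathsf R^n\Big)\le2^{-\kappa n}.$$

A lower bound on $C$ is needed, since one bit computes the xor of any number of copies of $x\oplus y$. If $C$ qubits compute $f$ with bounded error, then $O(Cn\log n)$ qubits compute $n$ copies, so the communication bounds are tight up to logarithmic factors. Some loss is expected, because a lossless direct sum theorem is false for distributional quantum communication [ATYY17]. We have not optimized $c$.

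Iyer and Rao [IR24] proved the classical analogue of Theorem 1 with $\tilde\Omega(C\sqrt n)$ in place of $\tilde\Omega(Cn)$. The models differ, so neither theorem implies the other. For interactive quantum protocols, we know of no earlier bound of the form $2^{-\Omega(n)}$ in terms of the communication complexity of an arbitrary problem.

### 1.1 From information to interpolation

The classical theory measures the information revealed by a protocol, divides it among the $n$ instances, and compresses. Barak, Braverman, Chen and Rao [BBCR10] obtained a $\sqrt n$ direct sum theorem this way. Exponentially small bounds followed for the direct product [BRWY13], for the xor with boundedly many rounds [Yu22], and for the xor in general [IR24]. There are also XOR lemmas for information complexity itself [SY25, She26], which concern constant advantage.

In the quantum setting, Touchette [Tou15] defined information complexity and proved a direct sum theorem for bounded rounds. Compressing general protocols was posed as an open problem in [BGKMT15]. Direct product theorems were proved for particular functions [KSW07], for one-way protocols [JK21a], and in terms of particular lower bounds: discrepancy [LSS08], generalized discrepancy [She12], and the quantum partition bound under product distributions [JK21b]. Jain, Pereszlényi and Yao [JPY12] asked for one even with boundedly many rounds.

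The classical proofs condition the transcript on a rare event, and a quantum protocol has no transcript. We keep the three steps of [IR24], but replace information by a norm.

- **Step 1.** An efficient protocol has small interpolated norm (Section 3).
- **Step 2.** The best correlation achievable with unit norm is submultiplicative over instances (Section 4).
- **Step 3.** An object of unit norm with correlation close to $1$ can be compressed to a short protocol (Sections 5–7).

For a tuple $A=(A_1,\dots,A_d)$ of matrices, write
$$\|A\|_{\rm col}=\Big\|\sum_kA_k^\dagger A_k\Big\|^{1/2},\qquad \|A\|_{\rm row}=\Big\|\sum_kA_kA_k^\dagger\Big\|^{1/2}.$$
A message from Alice, together with the local operations around it, acts as $\sum_kA_k\otimes B_k$ with $\|A\|_{\rm col},\|B\|_{\rm row}\le1$. For a message from Bob the two norms trade places. We interpolate between the two directions. Call a function *analytic* if it is bounded and continuous on the strip $0\le\mathrm{Re}\,\zeta\le1$ and holomorphic inside.

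**Definition 3.** A *link* $S$ of dimension $d$ consists of analytic $d$-tuples $A(\zeta)$ and $B(\zeta)$, depending on $x$ and on $y$ respectively, such that for all real $s$,
$$\|A(is)\|_{\rm col},\ \|B(is)\|_{\rm row},\ \|A(1+is)\|_{\rm row},\ \|B(1+is)\|_{\rm col}\le1.$$
Its *value* is $S(\zeta)=\sum_kA_k(\zeta)\otimes B_k(\zeta)$, which is a contraction by the maximum principle.

**Definition 4.** An *$(\epsilon,\theta,T)$-chain* is a product of values of links. First come at most two links evaluated in $[\epsilon,1-\epsilon]$, then at most $T$ links of dimension two evaluated at $\theta$ or $1-\theta$, and then at most two more links evaluated in $[\epsilon,1-\epsilon]$. The first link has domain $\mathbb C$, so the product is a bipartite vector $\psi=\psi_{xy}$, called the *output*.

For intuition, suppose Alice sends a classical message with distribution $p$, and Bob expects the distribution $p'$. The link $A_k=p_k^{(1-\zeta)/2}|k\rangle$, $B_k=(p'_k)^{\zeta/2}|k\rangle$ has squared norm about $e^{-\theta \mathsf D(p\|p')}$ at a small $\theta$. So a chain whose output is nearly a unit vector resembles a protocol with information $O(1/\theta)$.

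Steps 1 and 2 yield the following theorem.

**Theorem 5.** *Let $\epsilon>0$ be small. Set $\theta=\epsilon n/T$ if $T\ge4\epsilon n$, and $\theta=1/2$ otherwise.*

1. *If $\mathsf{adv}_{\mu^n}(T,f^{\oplus n})>2^{-\epsilon n}$, then some $(\epsilon,\theta,2T)$-chain has a scalar output with $\mathbb E_\mu[f\,\mathrm{Re}\,\psi]\ge1-O(\epsilon)$.*
2. *If $\mathsf{suc}_{\mu^n}(T,\mathsf R^n)>2^{-\epsilon n}$, then there are an $(\epsilon,\theta,2T)$-chain and operators $(B_z)_{z\in\mathcal Z}$ of Bob with $\|B\|_{\rm col}\le1$, such that*
$$\mathbb E_\mu\Big(\sum_{z:(x,y,z)\in\mathsf R}\|B_z\psi\|^2\Big)^{1/2}\ge1-O(\epsilon).$$

Roughly, a vector has *cost* $q$ if it is one branch of a protocol that exchanges $q$ qubits. The formal definition is in Section 2. Step 3 is the next theorem.

**Theorem 6.** *For every $(\epsilon,\theta,T)$-chain with output $\psi$, there is a vector $K$ such that $\|K-\psi\|\le1-\|\psi\|+O(\epsilon)$ on every input. Its cost is $\epsilon^{-O(1)}\theta^{-1}\log^{O(1)}(T/\theta)$ if $\theta\le1/4$, and $\epsilon^{-O(1)}$ if $\theta=1/2$.*

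To prove Theorem 6, we first show that a link of any dimension can be evaluated cheaply away from the boundary of the strip. A product of links is a link, so long products are cheap when all their factors are evaluated at one such point. The chain differs from such a product by corrections of total weight about $1/\theta$. The main difficulty is to locate the first correction coherently, which we do by hashing messages along a binary tree. The corrections are then summed by solving a linear system.

Several tools are borrowed. The norms come from Pisier's interpolation of operator spaces [Pis96], and anchoring comes from [BVY17]. Our hashing is modeled on the operator space Grothendieck theorem [PS02, RV14] and on decoupling [ADHW09]. We use Richardson extrapolation as in [TBG17], and the transfer function realization of Sz.-Nagy and Foias [SNF70]. The linear system is in the spirit of transducers [BJY24].

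### 1.2 Using interpolation to prove the main theorems

Fix $\epsilon$ small compared to $\gamma$, and $\kappa$ small compared to $\epsilon$. Suppose Theorem 1 or 2 fails, with $T\le\kappa Cn/\log^c(Cn)$ qubits. Apply Theorem 5 and then Theorem 6. For a suitable universal $c$, the resulting vector $K$ has cost
$$q\le O_\epsilon(1)+O_\epsilon\big((T/n)\log^c(Cn)\big)\le (C-1)/2.$$
In both parts of Theorem 5 we have $\mathbb E_\mu\|\psi\|\ge1-O(\epsilon)$, so $\mathbb E_\mu\|K-\psi\|=O(\epsilon)$.

For functions, a Hadamard test outputs a sign with mean $\mathrm{Re}\,K$. For relations, the players run the protocol for $K$ and Bob measures with $(B_z)$. This succeeds with probability at least $\sum_{z:(x,y,z)\in\mathsf R}\|B_zK\|^2$. In each case we get a $C$-qubit protocol with advantage or success probability $1-O(\epsilon)>1-\gamma$, a contradiction.

The minimax theorem gives the worst-case versions.

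**Corollary 7.** *Theorems 1 and 2 remain true when advantage and success probability are measured on the worst input.*

Section 2 collects general tools. Sections 3 and 4 prove Theorem 5. Section 5 shows how to hash one link, Section 6 applies this along a tree, and Section 7 proves Theorem 6.

## 2. Preliminaries

Input and output sets are finite, Hilbert spaces are finite dimensional, and logarithms are in base two.

### 2.1 The cost of an operator

An *operator* is a family $K=(K_{xy})$ of linear maps between bipartite spaces that do not depend on the inputs. Statements about operators are meant for all $x,y$. A *vector* is an operator with domain $\mathbb C$. An operator is *fixed* if it does not depend on the inputs, and *local* if it has the form $A_x\otimes B_y$.

Let $\mathcal C(q)$ be the closure of the set of operators
$$(1\otimes\langle\Omega|)\,W\,(1\otimes|\Omega\rangle).$$
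Here $\Omega$ is a fixed bipartite unit vector, and $W$ is a product of local contractions and at most $q$ swaps of a qubit of Alice with a qubit of Bob. Members of $\mathcal C(q)$ have *cost* $q$.

For square operators we may take $W$ unitary, by dilating the local contractions and adding the ancillas to $\Omega$. So if a vector $K$ has cost $q$, a protocol with $2q$ qubits produces a state whose component along $\Omega$ is arbitrarily close to $K$. If $K$ is a scalar, the players can run $W$ controlled on a shared EPR pair and measure that pair in the Hadamard basis. With one more bit, Bob gets a sign whose mean is arbitrarily close to $\mathrm{Re}\,K$.

In a direct sum $\bigoplus_jH_j$ of bipartite spaces, both players hold the label $j$. Operators are extended by zero where the two labels disagree.

**Lemma 8.**

1. *$\mathcal C(q)$ is closed under adjoints, and $\mathcal C(q)\mathcal C(q')\subseteq\mathcal C(q+q')$. Fixed unit vectors have cost zero.*
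2. *$\mathcal C(q)$ is closed under direct sums and absolutely convex combinations. A matrix with blocks in $\mathcal C(q)$, and at most $s$ nonzero blocks in each row and column, lies in $s\,\mathcal C(q)$.*
3. *A contraction that acts only on one player's space, and on registers and labels of $q$ further qubits, has cost $O(q)$.*
4. *If $H\in\mathcal C(q)$ is Hermitian and $m$ is odd, then the Chebyshev polynomial $\mathsf T_m(H)$ is within $\eta$ of $\mathcal C(O(m(q+\log(m/\eta))))$.*

*Proof.* Only the last claim of (1) needs an argument. It is embezzlement [vDH03]: for every state $\Psi$, local isometries take a suitable $\Omega$ arbitrarily close to $\Omega\otimes\Psi$.

For (2), tensor the states $\Omega$ and control the local operations on the label. Projecting onto equal labels is free, since it is an average of local phase rotations, selected by a maximally entangled state. Compressing a direct sum to a fixed state of the label gives a convex combination. A sparse block matrix is a sum of $s$ matrices with at most one block in each row and column.

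For (3), move the small registers to that player and back.

For (4), let $\Pi$ project onto $\Omega$. Alternating $W$ and $W^\dagger$, separated by $2\Pi-1$, applies $\mathsf T_m$ to the singular values of $\Pi W\Pi$ [GSLW19]. We implement the reflection as in [HL11]. Append $j-1$ copies of $\Omega$, and reflect about the subspace invariant under the cyclic shift of all $j$ copies. The shift is local, so phase estimation does this with $O(\log j)$ qubits. Projecting the extra copies onto $\Omega$ leaves an operator within $2/j$ of $2\Pi-1$. ∎

### 2.2 Linear systems

**Lemma 9.** *Let $\beta,\lambda\ge1$, $0<\eta<1/2$ and $m=(\beta\lambda/\eta)^2$. Let a square operator $L$, a vector $a$ and an operator $b$ each be within $\eta/m$ of $\beta\,\mathcal C(q)$. Suppose that $Lv=a$ and $L^\dagger u=b$ with $\|v\|,\|u\|\le\lambda$, and that $g=b^\dagger v$ has norm at most $1+\eta$. Then some $K$ of cost $O(m(q+\log m))$ satisfies $\|K-g\|\le1-\|g\|+O(\eta)$.*

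*Proof.* Replace $L,a,b,v,u$ by $L/\beta^2,a/\beta,b/\beta,\beta v,\beta u$. Round $m$ up to an integer that is $3$ modulo $4$, and let $t=\sqrt{\pi/m}$. Put
$$\tilde L=\begin{pmatrix}0&L^\dagger\\L&0\end{pmatrix},\quad\tilde a=\begin{pmatrix}0&b\\a&0\end{pmatrix},\quad\tilde v=\begin{pmatrix}v&0\\0&u\end{pmatrix},\quad\tilde g=\begin{pmatrix}0&g^\dagger\\g&0\end{pmatrix}.$$
Then $\tilde L\tilde v=\tilde a$ and $\tilde a^\dagger\tilde v=\tilde g$. Define
$$H=\frac12\begin{pmatrix}\tilde L&t\tilde a\\t\tilde a^\dagger&0\end{pmatrix},\quad e=\binom01,\quad e'=\binom{-t\tilde v}{1},\quad\Lambda=-\frac{\pi}{2m}\tilde g.$$
We have $He'=e\Lambda$ and $\|e'-e\|=O(\eta)$.

Let $H'\in\mathcal C(q)$ be the Hermitian matrix built from the approximations to $L,a,b$. The residual $\Delta=H'e'-e'\Lambda$ has norm $O(\eta/m)$. The Chebyshev recurrence gives
$$\mathsf T_m(H')e'-e'\mathsf T_m(\Lambda)=\Delta\,\mathsf U_{m-1}(\Lambda)+2\sum_{j=1}^{m-1}\mathsf T_j(H')\,\Delta\,\mathsf U_{m-1-j}(\Lambda).$$
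Since $\|\Lambda\|\le1/2$, the polynomials of the second kind satisfy $\|\mathsf U_j(\Lambda)\|\le2$. Hence $e^\dagger\mathsf T_m(H')e$ is within $O(\eta)$ of $\mathsf T_m(\Lambda)=\sin(\pi\tilde g/2)+O(m^{-2})$.

The lower left block of $\sin(\pi\tilde g/2)$ is $\sin(\pi\|g\|/2)\,g/\|g\|$. Finish with Lemma 8(4) and the inequality $r\le\sin(\pi r/2)\le1$ for $r\in[0,1]$. ∎

### 2.3 Facts from analysis

For $0<\theta<1$, let $\|A\|_\theta$ be the infimum of
$$\sup_s\max\{\|A(is)\|_{\rm col},\|A(1+is)\|_{\rm row}\}$$
over analytic tuples with $A(\theta)=A$. Let $\|A\|_0=\|A\|_{\rm col}$ and $\|A\|_1=\|A\|_{\rm row}$.

Given parameters $\theta_1,\dots,\theta_m$ and a tensor $\mathbf A\in\mathbb C^{d_1}\otimes\dots\otimes\mathbb C^{d_m}$, define
$$\|\mathbf A\|=\inf\prod_t\|A^t\|_{\theta_t}\quad\text{over all factorizations}\quad\mathbf A_{k_1\dots k_m}=A^m_{k_m}\cdots A^1_{k_1}.$$
The matrices may have any sizes for which the product is $1\times1$.

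**Fact 10.** *This is a norm. Under the pairing $\langle\mathbf A,\mathbf B\rangle=\sum_k\mathbf A_k\mathbf B_k$, its dual is the norm with parameters $1-\theta_1,\dots,1-\theta_m$.*

Indeed, $\|\cdot\|_\theta$ is the matrix norm of the operator space $(C_d,R_d)_\theta$, whose dual is $(C_d,R_d)_{1-\theta}$ [Pis96]. The tensor norm is the Haagerup norm, which is associative and, in finite dimensions, self-dual [ER91, Pis03]. Note that
$$\langle\mathbf A,\mathbf B\rangle=\Big(\sum_kA^m_k\otimes B^m_k\Big)\cdots\Big(\sum_kA^1_k\otimes B^1_k\Big).\tag{1}$$

**Fact 11** [HT99]. *Let $\Gamma_k$ be independent $D\times D$ matrices with independent complex Gaussian entries of variance $1/D$. For every tuple $A$ of matrices, almost surely*
$$\limsup_{D\to\infty}\Big\|\sum_kA_k\otimes\Gamma_k\Big\|\le\|A\|_{\rm col}+\|A\|_{\rm row}.$$

If $0\le X,Y\le1$ and $\|\iota\|\le2$, then
$$\|X^{1/2}\iota-\iota Y^{1/2}\|=O(\|X\iota-\iota Y\|^{1/2}).\tag{2}$$
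This follows from $X^{1/2}=\pi^{-1}\int_0^\infty X(X+t)^{-1}t^{-1/2}dt$ and the resolvent identity.

The next lemma removes Gaussian noise.

**Lemma 12.** *Let $\ell=\log(1/\delta)\ge2$ and $\theta\in[\vartheta,1-\vartheta]$. Let $\Phi$ be an operator-valued analytic function of $m\le1/\delta$ variables, of norm at most $1$. Let $\xi\in\mathbb R^m$ be a centered Gaussian vector with variances at most $\ell$. Then $\Phi(\theta,\dots,\theta)$ is within $O(\delta)$ of*
$$\sum_jc_j\,\mathbb E\,\Phi(\theta+i\sigma_j\xi_1,\dots,\theta+i\sigma_j\xi_m),$$
*where $\sum_j|c_j|=O(\log\ell)$ and $\vartheta/(64\ell^2)\le\sigma_j\le\vartheta/(16\ell)$.*

*Proof.* Except with probability $\delta^2$, all $|\xi_t|\le4\ell$. For such $\xi$, the function $r\mapsto\Phi\big((\theta+ir\vartheta\xi_t/(16\ell))_t\big)$ is holomorphic and bounded by $1$ on $|r|\le2$. So on $[-1,1]$ it is within $2^{1-k}$ of a polynomial of degree less than $k$.

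Interpolate at the $k=2\lceil\ell\rceil$ Chebyshev nodes, and evaluate at $r=0$. The Lebesgue constant is $O(\log k)$, and every node has absolute value at least $1/k$. By the symmetry of $\xi$, the signs of the nodes do not matter. ∎

## 3. Efficient protocols have small norm

We begin the proof of Theorem 5. Take a $T$-qubit protocol with advantage or success probability above $2^{-\epsilon n}$, and fix its public coins.

First we anchor the problem. Let $\mu'$ be obtained from $\mu$ by replacing $x$ with a new symbol $\bot$ with probability $1/2$. Set $f(\bot,y)=1$, and accept every output on $(\bot,y)$.

On inputs from $(\mu')^n$, Alice first sends $n$ bits that locate the symbols $\bot$. The players fill those coordinates with shared samples from $\mu$, drawn from their entanglement, and run the protocol. In the xor case, Bob multiplies the output by the values of $f$ on these samples. The advantage or success probability does not decrease.

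Purify the protocol. The expectation of an observable $O$ of Bob is then $\langle\Omega|\mathcal U^\dagger O\,\mathcal U|\Omega\rangle$, where $\Omega$ is the shared state and $\mathcal U$ is the isometry of the protocol. This is a product as in (1). We give Alice's factors the following parameters, and give Bob's the complementary ones.

- The state $\Omega=\sum_k\sqrt{\lambda_k}|kk\rangle$ has parameter $1/2$. Both tuples are $(\lambda_k^{1/4}|k\rangle)_k$. They have norm at most $1$, as witnessed by $\lambda_k^{(1-\zeta)/2}|k\rangle$.
- The $n$-bit message has parameter $\epsilon$.
- Each remaining qubit has parameter $\theta$ if Alice sends it, and $1-\theta$ otherwise.
- The factors of $\langle\Omega|\mathcal U^\dagger$ are the adjoints of these, with complementary parameters.

The row and column norms of a $d$-tuple differ by a factor of at most $\sqrt d$. So the extension $d^{-(\zeta-\theta)/2}A$ shows that $\|A\|_\theta\le d^{\theta/2}\|A\|_{\rm col}$. Symmetrically, $\|A\|_{1-\theta}\le d^{\theta/2}\|A\|_{\rm row}$. Since $\theta T\le2\epsilon n$, the players' tensors satisfy
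$$\|\mathbf A_x\|,\|\mathbf B_y\|\le2^{\epsilon n+\theta T}\le2^{3\epsilon n}.\tag{3}$$

In the xor case, $O$ is Bob's output. Let $\mathcal E_0=\dots=\mathcal E_n$ be the normed space of Bob's tensors, and let $\mathsf P_{xy}$ be multiplication by $f(x,y)$.

For relations, we insert $n$ pairs of factors into Bob's tensor in place of $O$. The $i$th pair applies $\langle z|$ and then $|z'\rangle$ to the $i$th output register, measured in the column norm and the row norm respectively. Both have norm $1$, so (3) still holds. Let $\mathcal E_i$ be the space in which only the pairs $i+1,\dots,n$ are present. Let $\mathsf P_{xy}:\mathcal E_{i-1}\to\mathcal E_i$ remove the first pair, by summing over $z=z'$ with $(x,y,z)\in\mathsf R$. It is a contraction, because it replaces the pair by an operator $\sum_zB'_zB_z$ of norm at most $\|B'\|_{\rm row}\|B\|_{\rm col}$.

In both cases we have shown that
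$$\mathbb E_{(\mu')^n}\big\langle\mathbf A_x,\mathsf P_{x_ny_n}\cdots\mathsf P_{x_1y_1}\mathbf B_y\big\rangle>2^{-\epsilon n}.\tag{4}$$

## 4. Correlation is submultiplicative

On a single coordinate with distribution $\mu'$, define
$$\Lambda_i:L_2(y;\mathcal E_{i-1})\to L_2(x;\mathcal E_i),\qquad(\Lambda_i\mathbf B)(x)=\mathbb E[\mathsf P_{xy}\mathbf B_y\mid x].$$
Apply $\Lambda_1,\dots,\Lambda_n$ to the tensor in (4), one coordinate at a time, holding the other coordinates fixed. The coordinates are independent, so by Fubini's theorem the $i$th application multiplies the $L_2$ norm by at most $\|\Lambda_i\|$. By (3) and (4), $\prod_i\|\Lambda_i\|\ge2^{-7\epsilon n}$. Thus $\|\Lambda_i\|\ge1-5\epsilon$ for some $i$.

By Fact 10, there are tensors $\mathbf A_x,\mathbf B_y$ for a single instance, with norms $\alpha(x),\beta(y)$, such that
$$\mathbb E_{\mu'}\alpha^2=\mathbb E_{\mu'}\beta^2=1,\qquad\mathbb E_{\mu'}[\alpha\beta g]\ge1-5\epsilon.$$
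Here $g=\mathrm{Re}\langle\mathbf A_x,\mathsf P_{xy}\mathbf B_y\rangle/(\alpha\beta)\in[-1,1]$, and $g=0$ when $\alpha\beta=0$. It follows that
$$\mathbb E_{\mu'}\big[(\alpha-\beta)^2/2+\alpha\beta(1-g)\big]\le5\epsilon.$$

The anchor now forces the weights to be nearly constant. Each of $\mathbb E(\alpha(\bot)-\beta)^2$, $\mathbb E_\mu(\alpha-\beta)^2$ and $\mathbb E_\mu[\alpha\beta(1-g)]$ is $O(\epsilon)$. Since $\|\beta\|_2=1$, both $\alpha$ and $\beta$ are within $O(\sqrt\epsilon)$ of $1$ in $L_2(\mu)$. So $\Pr_\mu[\alpha\beta<1/4]=O(\epsilon)$, and therefore
$$\mathbb E_\mu[g]\ge1-O(\epsilon).$$

Factor $(1-\epsilon)\mathbf A_x/\alpha(x)$ and $(1-\epsilon)\mathbf B_y/\beta(y)$ into tuples of norm less than $1$, using zero tuples when the weight is zero. Pad the matrices to sizes independent of the inputs. Choose analytic extensions of the tuples, and replace $\zeta$ by $1-\zeta$ in Bob's. By (1) this gives a product of links, which proves part 1 of Theorem 5.

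For part 2, let $\psi$ be the product of the factors that precede the first output pair $B,B'$. These form a chain. All later factors are contractions, so
$$(1-\epsilon)^2|g|\le\Big\|\sum_{z:(x,y,z)\in\mathsf R}B_z'B_z\psi\Big\|\le\Big(\sum_{z:(x,y,z)\in\mathsf R}\|B_z\psi\|^2\Big)^{1/2}.$$
This completes the proof of Theorem 5. ∎

## 5. Defects and hashing

### 5.1 Defects

Suppose $\|A\|_{\rm col},\|B\|_{\rm row}\le1$. Regard $A$ as the contraction $\sum_k|k\rangle\otimes A_k$ that emits a message, and $B$ as the contraction $\sum_k\langle k|\otimes B_k$ that absorbs it. We call $S=BA$ a *one-way operator*. Writing $D_A=(1-A^\dagger A)^{1/2}$, its *defect* is
$$\partial S=(D_A,\ D_BA),$$
an operator into a direct sum. It records the branches in which a player rejects. It depends on the pair $A,B$, which will always be clear.

The same definitions apply with the players exchanged. So $S^\dagger=A^\dagger B^\dagger$ is one-way too, and we write $\partial S^\dagger$ for its defect. Multiplying the standard unitary dilations of $A$ and $B$ gives a unitary of cost $O(\log d)$,
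$$W_S=\begin{pmatrix}S&(\partial S^\dagger)^\dagger\\\partial S&X_S\end{pmatrix}.$$
In particular,
$$(\partial S)^\dagger\partial S=1-S^\dagger S,\qquad(\partial S)S^\dagger=-X_S\,\partial S^\dagger.\tag{5}$$

The *product* $S_2S_1$ of one-way operators with the same direction has tuples $A_2A_1$ and $B_2B_1$, and sends both messages. The *mixture* $\sum_j\pi_jS_j$, for a distribution $\pi$, has tuples $(\sqrt{\pi_j}A_j)_j$ and $(\sqrt{\pi_j}B_j)_j$. Products and mixtures of links are links.

**Lemma 13.** *Let $d$ be the dimension of the product or mixture. In each case there is an $R$ of cost $O(\log d)$ such that:*

1. $R\,\partial(S_2S_1)=(\partial S_1,\ (\partial S_2)S_1)$;
2. $R\,\partial S=\big(\sqrt{\pi_j}\,\partial S_j,\ \sqrt{\pi_j}(S_j-S)\big)_j$ *for* $S=\sum_j\pi_jS_j$.

*Proof.* If $X^\dagger X=D^2$, then $X=YD$ for a partial isometry $Y$. We use this on one player's side at a time, together with Lemma 8(3).

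For the product, Alice turns $D_{A_2A_1}$ into $(D_{A_1},D_{A_2}A_1)$, and Bob does the same with $D_{B_2B_1}$. This gives
$$D_{A_1},\qquad D_{A_2}A_1,\qquad D_{B_1}A_2A_1,\qquad D_{B_2}A_2S_1.$$
Bob applies the isometry $(D_{B_1},B_1)$ to the second term, obtaining $D_{A_2}D_{B_1}A_1$ and $D_{A_2}S_1$. Alice uses the contraction $(D_{A_2}\ \ A_2^\dagger)$ to merge the first of these with the third term. The result is $D_{B_1}A_1$. All four components are now present.

For the mixture, $D_A^2=\sum_j\pi_jD_{A_j}^2$. Let $\hat B=\bigoplus_jB_j$, and let $\Pi$ project the index onto $(\sqrt{\pi_j})_j$. Then $D_B^2=\bigoplus_jD_{B_j}^2+\hat B^\dagger(1-\Pi)\hat B$. The claim follows because $(1-\Pi)\hat BA=(\sqrt{\pi_j}(S_j-S))_j$. ∎

### 5.2 Trigonometric links

Fix an integer $P$. A link is *trigonometric with band $E$* if
$$A(\zeta)=\sum_eA_e2^{e\zeta},\qquad B(\zeta)=\sum_eB_e2^{-e\zeta},$$
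where $e$ ranges over $P^{-1}\mathbb Z\cap[-E,E]$. Such a link has period $\tau=2\pi P/\ln2$ in $\mathrm{Im}\,\zeta$. By Bernstein's inequality, its value is $O(E)$-Lipschitz in $\mathrm{Im}\,\zeta$. Let $\mathbb G$ be the cyclic group of $M$ equally spaced points modulo $\tau$, represented in $[-\tau/2,\tau/2)$.

**Lemma 14.** *Let $S$ be a link of dimension $d$, and let $\theta\in[\vartheta,1-\vartheta]$. If $P\ge(d/\delta)^{O(1)}$, there is a trigonometric link of dimension $d$ and band $(P/\vartheta)^{O(1)}$ whose value at $\theta$ is within $\delta$ of $S(\theta)$.*

*Proof.* Let $\delta'$ be a small multiple of $\delta/d^2$. Replace $A$ by its periodization
$$\sum_{j\in\mathbb Z}e^{\delta'(\zeta+ij\tau-\theta)^2}A(\zeta+ij\tau).$$
The boundary norms stay below $1+O(\delta')$, and $A(\theta)$ moves by $O(\sqrt d\,\delta')$. Now take a Fejér mean, which does not increase the boundary norms. On the line through $\theta$, the tuple is $O(\sqrt d/\vartheta)$-Lipschitz by Cauchy's estimate, so a mean of polynomial degree moves $A(\theta)$ by at most $\delta'$. Rescale, and treat $B$ in the same way. ∎

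### 5.3 Hashing a link

After a little smoothing, the message of any link can be replaced by a short hash. The defect of the original link can still be recovered, at the price of sending about as much as the original message.

**Lemma 15.** *Let $S$ be a trigonometric link of dimension $d$ and band $E\ge1$. Let $\sigma\le1$, $P\ge1/\delta$, and let $M$ exceed a sufficiently large fixed power of $PE/\sigma$. Put $w=\Theta(\sigma^{-1}\log(1/\delta))$.*

*There is a distribution $\pi$ on $\mathbb G$, independent of $S$, within $\delta$ in total variation of a centered Gaussian of standard deviation $\sigma$ rounded to $\mathbb G$, with the following property. Let $\bar S(\zeta)=\sum_s\pi(s)S(\zeta+is)$. There are an isometry $\omega$ that appends a fixed state, and a trigonometric link $S'$ of dimension $2^{O(w)}$ and band $\max\{E,w+1\}$, such that for every real $s$:*

1. $\|S'(is)\omega-\omega\bar S(is)\|\le\delta$;
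2. $\|R\,\partial S'(is)\omega-\partial\bar S(is)\|\le\delta$ *for some $R$ of cost $O(w+\log(dM))$.*

*Proof.* We relabel the message, balance its row and column norms, and then hash it.

*Labels.* For $u\in P^{-1}\mathbb Z$, let $\alpha(u)$ be proportional to $\exp(-(\sigma u\ln2)^2)$ when $|u|\le w$, and zero otherwise. Normalize so that $\|\alpha\|_2=1$. Put $\hat\alpha(s)=M^{-1/2}\sum_u\alpha(u)2^{ius}$ and $\pi=\hat\alpha^2$. By Parseval's identity $\pi$ is a distribution, and by Poisson summation it is close to the rounded Gaussian. Define
$$\tilde A_u(\zeta)=\sum_e\alpha(u-e)A_e2^{e\zeta},\qquad\tilde B_u(\zeta)=\sum_e\alpha(u-e)B_e2^{-e\zeta}.$$
Their discrete Fourier transforms in $u$ are $\hat\alpha(s)A(\zeta+is)$ and $\hat\alpha(s)B(\zeta+is)$. So $(\tilde A,\tilde B)$ is the mixture $\bar S$, written in another basis of the message space.

Multiplying $\tilde A_u$ by $2^{\pm u}$ has the same effect as replacing $\zeta$ by $\zeta\pm1$ and $\alpha(u)$ by $2^{\pm u}\alpha(u)$. The new window has norm at most $2^w$. Arguing similarly for $\tilde B$, we find that
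$$\|(2^u\tilde A_u(is))_u\|_{\rm row},\quad\|(2^{-u}\tilde B_u(is))_u\|_{\rm col},\quad\|(2^{-u}\tilde A_u(1+is))_u\|_{\rm col},\quad\|(2^u\tilde B_u(1+is))_u\|_{\rm row}\tag{6}$$
are all at most $2^w$. Without the weights $2^{\pm u}$, they are at most $\sqrt d$.

*Balancing.* For each integer $j$ there are fixed tuples $A^j,B^j$ of dimension $4^{|j|}$ with
$$\|A^j\|_{\rm col},\|B^j\|_{\rm row}\le1,\qquad\|A^j\|_{\rm row}\le2^j,\qquad\|B^j\|_{\rm col}\le2^{-j},$$
such that $\sum_lA^j_l\otimes B^j_l$ fixes a common state $\Omega_1$ to any desired accuracy. For $j\le0$, create a maximally entangled state with $A_l=2^j|l\rangle$ and $B_l=|l\rangle$, and absorb it into $\Omega_1$ by reversing embezzlement. For $j>0$, embezzle such a state, and remove it with $A_l=\langle l|$ and $B_l=2^{-j}\langle l|$.

Let $j(u)$ be $\lfloor u\rfloor$, clipped to absolute value at most $\lceil\log d\rceil$. With $j=j(u)$, define
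$$\hat A_{u,l}(\zeta)=\tilde A_u(\zeta)\otimes2^{-j\zeta}A^j_l,\qquad\hat B_{u,l}(\zeta)=\tilde B_u(\zeta)\otimes2^{j\zeta}B^j_l.$$
This is a link of dimension $\hat d=O(d^3M)$ and band $\max\{E,w+1\}$. We have $2^{\pm j}\le2\cdot2^{\pm u}+1/d$. So by (6), on both boundary lines, the row *and* column norms of both tuples are at most $\lambda=2^{w+2}$.

*Hashing.* Let $d'=2^{O(w)}$ be much larger than $\lambda^2/\delta^4$. For $h\le d'$ and $k\le\hat d$, take independent matrices $\Gamma_{hk}$ as in Fact 11. Let $\Phi$ be the maximally entangled state of dimension $D$, and set
$$A'_h=\frac1{\sqrt{d'}}\sum_k\hat A_k\otimes\Gamma_{hk},\qquad B'_h=\frac1{\sqrt{d'}}\sum_k\hat B_k\otimes\overline{\Gamma}_{hk}.$$
By Fact 11, $\|A'\|_{\rm col}\le\|\hat A\|_{\rm col}+\|\hat A\|_{\rm row}/\sqrt{d'}+o(1)$ as $D\to\infty$, and similarly for the other three norms. By compactness this holds simultaneously for all inputs and boundary points. After scaling by $1-O(\lambda/\sqrt{d'})$, we obtain the link $S'$.

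*Analysis.* Fix $\zeta=is$. We claim that each of the last two stages changes the current pair $(A,B)$ to a pair $(A',B')$ satisfying
$$A'\omega\simeq\iota A,\quad A'^\dagger\iota\simeq\omega A^\dagger,\quad B'\iota\simeq\omega B,\quad B'^\dagger\omega\simeq\iota B^\dagger,\quad R_0\iota\simeq1.\tag{7}$$
Here $\simeq$ allows an error that is a small multiple of $\delta^2$. The map $\omega$ appends the state used in that stage, $\iota$ is a fixed map on the message with $\|\iota\|\le2$, and $R_0$ has cost $O(w+\log(dM))$.

For balancing, $A'=Q_AA$ and $B'=BQ_B$, where $Q_A,Q_B$ are contractions with $Q_BQ_A\omega$ arbitrarily close to $\omega$. Take $\iota=Q_A\omega$ and $R_0=\omega^\dagger Q_B$. Both contractions nearly preserve the norms of the relevant vectors, which gives (7).

For hashing, take
$$\iota|k\rangle=\frac1{\sqrt{d'}}\sum_h|h\rangle\otimes(\Gamma_{hk}\otimes1)\Phi.$$
Before scaling, the first and fourth relations are exact. For $\Psi=\sum_k|k\rangle\Psi_k$,
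$$(B'\iota-\omega B)\Psi=\frac1{d'}\sum_{h,k,l}B_l\Psi_k\otimes\big((\Gamma_{hk}\Gamma_{hl}^\dagger-\delta_{kl})\otimes1\big)\Phi.$$
By Wick's formula and concentration, the vectors in the last tensor factor become orthonormal as $D\to\infty$. So the squared error tends to
$$\frac1{d'}\sum_{k,l}\|B_l\Psi_k\|^2\le\frac{\|B\|_{\rm col}^2}{d'}\|\Psi\|^2.$$
This proves the third relation, and the second is symmetric.

To construct $R_0$, choose $D=D_1D_2$ with $D_1=O(\hat d/\delta^2)$ large and $D_2\to\infty$. Alice sends the factor $\mathbb C^{D_1}$ of her half of $\Phi$. Splitting each $\Gamma_{hk}$ into blocks shows that $\iota$ is now the same hash, with $d'D_1^2$ values of $h$ and matrices of size $D_2$. Bob applies the hashed version of the tuple $(|k\rangle)_k$, whose row norm is $1$ and whose column norm is $\sqrt{\hat d}$. By the calculation above, this recovers the message, and the remaining state is projected away. This proves (7).

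From (7) we get
$$B'A'\omega\simeq\omega BA,\qquad A'^\dagger A'\omega\simeq\omega A^\dagger A,\qquad B'^\dagger B'\iota\simeq\iota B^\dagger B.$$
By (2), the new defect applied to $\omega$ is within a small multiple of $\delta$ of $(\omega D_A,\ \iota D_BA)$. Applying $\omega^\dagger\oplus R_0$ recovers the old defect. Composing the two stages proves the lemma. ∎

**Corollary 16.** *If $S$ is any link and $\theta\in[\vartheta,1-\vartheta]$, then $S(\theta)$ is within $\delta$ of $q\,\mathcal C(q)$, where $q=(\vartheta^{-1}\log(1/\delta))^{O(1)}$.*

*Proof.* Work with accuracy $\delta^2$. By Lemma 14 we may assume that $S$ is trigonometric. By Lemma 12, it suffices to treat $\bar S(\theta)$ for $\sigma=1/q$. This is the average of the boundary values of $\bar S$ under harmonic measure. By Lemma 15(1), each $\bar S(is)$ is close to $\omega^\dagger S'(is)\omega$, which has cost $O(w)$. Exchanging the players handles the other boundary line. ∎

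## 6. Finding the first defect

We fix some conventions for the rest of the paper. Let $T$ be a large power of two, and put
$$\delta=T^{-c_0},\qquad\ell=\log(1/\delta),\qquad\vartheta=1/\ell,$$
for a large constant $c_0$. The parameters $P\ge1/\delta$, $E$ and $M$ are all at most $\delta^{-O(1)}$. We choose $M$ last, large enough for every use of the grid.

Write $K\approx K'$ if $\|K-K'\|\le T^{O(1)}\delta$, with an exponent independent of $c_0$. Call $K$ *cheap* if $K\approx K'$ for some $K'\in q\,\mathcal C(q)$ with $q=\ell^{O(1)}$.

**Proposition 17.** *Let $Y_1,\dots,Y_T$ be trigonometric links of dimension $\delta^{-O(1)}$ on a common space. Let $F_t$ be operators such that for every $s\in\mathbb G$ with $|s|\le2$, we have $F_t=R\,\partial Y_t(is)$ for some $R\in O(1)\,\mathcal C(\ell^{O(1)})$. Then*
$$\mathcal F=\big(F_tY_{t-1}(\vartheta)\cdots Y_1(\vartheta)\big)_{t\le T}$$
*is cheap. The same holds for the links in any dyadic subinterval.*

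*Proof.* Rescale the $F_t$ so that each $R$ has cost $\ell^{O(1)}$. The function
$$\mathcal F(\zeta_1,\dots,\zeta_T)=\big(F_tY_{t-1}(\zeta_{t-1})\cdots Y_1(\zeta_1)\big)_t$$
is analytic and has norm at most $\sqrt T$. Take an independent standard Gaussian for each dyadic interval of length at least two, and let $\xi_t$ be the sum of those whose intervals contain $t$. Put
$$\mathcal F_\sigma(\zeta)=\mathbb E\,\mathcal F(\zeta+i\sigma\xi_1,\dots,\zeta+i\sigma\xi_T).$$
By Lemma 12, it suffices to show that $\mathcal F_\sigma(\vartheta)$ is cheap for $\vartheta/(64\ell^2)\le\sigma\le\vartheta/(16\ell)$.

Next we move to the boundary. Apply the Poisson formula at $\vartheta$ to
$$\exp\big(\ell(\zeta-\vartheta)^2-2\ell(\zeta-\vartheta)\big)\,\mathcal F_\sigma(\zeta).$$
The multiplier equals $1$ at $\vartheta$. Its modulus is at most $e^{3-\ell s^2}$ at $\zeta=is$, and at most $e^{1-\ell}$ on the other boundary line. So up to $\approx$, the operator $\mathcal F_\sigma(\vartheta)$ is a combination of the $\mathcal F_\sigma(is)$ with $|s|\le1$, of total weight $O(1)$. By Lipschitz continuity we may take $s\in\mathbb G$.

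Let $\pi$ be the distribution from Lemma 15. For $s\in\mathbb G$, define $Y_{\{t\}}[s]=Y_t(is)$. Define $\mathcal F_{\{t\}}[s]$ to be $F_t$ if $|s|\le2$, and zero otherwise. For a dyadic interval $I$ with halves $I_1,I_2$, define
$$Y_I[s]=\mathop{\mathbb E}_{s'\sim\pi}Y_{I_2}[s+s']\,Y_{I_1}[s+s'],$$
$$\mathcal F_I[s]=\mathop{\mathbb E}_{s'\sim\pi}\big(\mathcal F_{I_1}[s+s'],\ \mathcal F_{I_2}[s+s']\,Y_{I_1}[s+s']\big).$$
Couple the samples from $\pi$ with the Gaussians. Except with probability $O(T\delta)$, they agree up to rounding, and every accumulated shift is at most $1$. Hence $\mathcal F_{[1,T]}[s]\approx\mathcal F_\sigma(is)$ for $|s|\le1$.

It remains to implement $\mathcal F_I[s]$. We construct links $S_I$, isometries $\omega_I$ that append fixed states, and operators $R_I[s]$ of cost $\ell^{O(1)}$, such that for all $s\in\mathbb G$,
$$S_I(is)\,\omega_I\approx\omega_IY_I[s],\qquad R_I[s]\,\partial S_I(is)\,\omega_I\approx\mathcal F_I[s].\tag{8}$$
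At a leaf, take $S_{\{t\}}=Y_t$. At an internal node, let $S_I$ be the link that Lemma 15 produces from $S_{I_2}S_{I_1}$, where the two children use disjoint appended states. Its dimension is $2^{O(w)}$ with $w=\ell^{O(1)}$, whatever the dimensions of the children. The band at most doubles at each level once it exceeds $w+1$, so one grid serves all levels. Lemma 15(1) gives the first relation in (8).

The operator $R_I[s]$ acts as follows.

1. By Lemma 15(2), it recovers the defect of the mixture over $s'$.
2. By Lemma 13(2), it recovers $\sqrt{\pi(s')}\,\partial(S_{I_2}S_{I_1})$, evaluated at $i(s+s')$, in the summand labeled $s'$.
3. By Lemma 13(1), it splits each summand into $\partial S_{I_1}$ and $(\partial S_{I_2})S_{I_1}$.
4. It projects away the appended state of the other child, and applies $R_{I_1}[s+s']\oplus R_{I_2}[s+s']$.
5. It contracts the label $s'$ with the fixed vector $\sqrt\pi$.

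This gives the second relation in (8). Every operation is a contraction, so the errors grow by a constant factor per level, and hence by $T^{O(1)}$ in total. The recursive calls form a direct sum, so their cost is paid only once. Each of the $\log T$ levels adds $\ell^{O(1)}$ to the cost. Finally, $\partial S_I(is)\,\omega_I$ has cost $\ell^{O(1)}$, so $\mathcal F_I[s]$ is cheap. ∎

## 7. Compressing chains

Here we prove Theorem 6. We may assume that $\epsilon$ is small.

If $\theta=1/2$, the middle links combine into a single link. So $\psi$ is a product of at most five operators covered by Corollary 16. Use that corollary with accuracy a large power of $\epsilon$, and apply Lemma 9 with $L=1$, $a=\psi$ and $b=1$.

From now on $\theta\le1/4$. Pad the chain with identity links, so that $T$ is a large power of two with $T\ge1/\theta$ and $T\ge1/\epsilon$. Pad the spaces so that all the middle links act on one space. By Lemma 14, we may assume that these links are trigonometric.

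### 7.1 One link as a feedback loop

Fix a middle link $U$. Let $\nu$ be the distribution on $\mathbb G$ proportional to $\mathrm{sech}(\pi s)$. Give each boundary point $\zeta=is$ or $\zeta=1+is$, with $s\in\mathbb G$, the weight $\nu_\zeta=\nu(s)/2$. This is a discretization of the harmonic measure of $1/2$.

Each boundary value $U(\zeta)$ is one-way. Let $W=\bigoplus_\zeta W_{U(\zeta)}$, and let $J$ be the isometry that places $\sqrt{\nu_\zeta}$ times its argument in the first block of each summand. With $\Pi^\perp=1-JJ^\dagger$, define
$$N=J^\dagger WJ,\qquad G=\Pi^\perp WJ,\qquad G_*=J^\dagger W\Pi^\perp,\qquad X=\Pi^\perp W\Pi^\perp.$$
These are cheap. Explicitly,
$$N=\sum_\zeta\nu_\zeta U(\zeta),\qquad G=\big(\sqrt{\nu_\zeta}\,(U(\zeta)-N,\ \partial U(\zeta))\big)_\zeta,$$
and $G_*^\dagger$ is given by the same formula for the adjoints. Since $W$ is unitary,
$$NN^\dagger=1-G_*G_*^\dagger,\qquad NG^\dagger=-G_*X^\dagger,\qquad G_*^\dagger N=-X^\dagger G.\tag{9}$$

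The function $\varphi(\zeta)=\tan(\frac\pi2(\zeta-\frac12))$ maps the strip onto the unit disc. Let $\zeta_0$ be an interior point, and put $r=\varphi(\zeta_0)$. Let $\chi$ act on the summand $\zeta$ as the scalar $r\overline{\varphi(\zeta)}/(1-r\overline{\varphi(\zeta)})$. A direct calculation gives
$$\|\chi\|\le\frac1{1-|r|}\le\frac{2\cosh(\pi\,\mathrm{Im}\,\zeta_0)}{\sin(\pi\,\mathrm{Re}\,\zeta_0)}.\tag{10}$$
Whenever this bound is $\delta^{-O(1)}$, we have
$$J^\dagger\chi J\approx0,\qquad J^\dagger\chi W^\dagger J\approx0,\qquad J^\dagger\chi WJ\approx U(\zeta_0)-N.\tag{11}$$
For the exact harmonic measure these are Cauchy's formula on the disc. The integrands have norms and Lipschitz constants $\delta^{-O(1)}$, so the Riemann sums are accurate for large $M$.

Expand $G_*=J^\dagger W-NJ^\dagger$ and $G=WJ-JN$. Since $\chi$ commutes with $W$, (11) gives
$$U(\zeta_0)\approx N+G_*\,\chi W^\dagger\,G.\tag{12}$$

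Now let $\zeta_0\in\{\theta,1-\theta\}$ be the point at which the chain evaluates $U$. Here $\chi$ is large, so we rewrite (12) as a linear equation. We have $|r|=\tan(\pi/4-\pi\theta/2)$, so $|r|>1/3$ and $|r|/(1-|r|)\le1/\theta$. Let $\varphi$ also denote multiplication by $\varphi(\zeta)$ on the summands, and define
$$Z=r^{-1}\varphi W-X,\qquad\tilde U=N+G_*Z^{-1}G.$$
The operator $Z$ is cheap. Since $\varphi W$ is unitary, $\|Z\|\le4$ and $\|Z^{-1}\|\le1/\theta$.

**Lemma 18.** *We have $\tilde U\approx U(\zeta_0)$. Moreover, for all vectors $\psi,\phi$,*
$$\|Z^{-1}G\psi\|^2\le\frac{\|\psi\|^2-\|\tilde U\psi\|^2}\theta,\qquad\|(Z^\dagger)^{-1}G_*^\dagger\phi\|^2\le\frac{\|\phi\|^2-\|\tilde U^\dagger\phi\|^2}\theta.$$

*Proof.* Let $Q=\chi(J-W^\dagger JU(\zeta_0))$. By (11), $J^\dagger Q\approx0$ and $J^\dagger WQ\approx U(\zeta_0)-N$. Therefore
$$G_*Q\approx U(\zeta_0)-N,\qquad XQ\approx WQ-J(U(\zeta_0)-N).$$
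Since $r^{-1}\varphi\chi=1+\chi$, we also have $r^{-1}\varphi WQ=WQ+WJ-JU(\zeta_0)$. Subtracting gives $ZQ\approx G$, which proves the first claim.

Let $v=Z^{-1}G\psi$. The two components of $W(J\psi+\Pi^\perp v)$, in the range of $J$ and in its complement, are $J\tilde U\psi$ and $r^{-1}\varphi Wv$. Hence
$$\|\tilde U\psi\|^2+|r|^{-2}\|v\|^2\le\|\psi\|^2+\|v\|^2.$$
This gives the first inequality. The second is the same argument for $W^\dagger$. ∎

### 7.2 Making the defects visible from one side

The operator $G$ involves both boundary lines, while Proposition 17 uses only one. We fix this by running the link forward, backward and forward again. Define links
$$V(\zeta)=\sum_s\nu(s)U(\zeta+is),\qquad V^*(\zeta)=V(1-\bar\zeta)^\dagger,\qquad Y=\tfrac12(V+VV^*V).$$
The tuples of $V^*$ are the adjoints of those of $V$ at $1-\bar\zeta$. The link $Y$ is trigonometric, of dimension $O(M^3)$.

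**Lemma 19.**

1. *$Y(\vartheta)\approx N+G_*X'G$ for a cheap operator $X'$.*
2. *For every $s_0\in\mathbb G$ with $|s_0|\le2$, there are $R,R'\in O(1)\,\mathcal C(O(\ell))$ such that $G=R\,\partial Y(is_0)$ and $G_*^\dagger=R'\,\partial(Y(is_0)^\dagger)$.*

*Proof.* For (1), discard the terms of $V(\vartheta)$ with $|s|>\ell$, which have total weight $O(\delta)$. Apply (12) to the remaining terms. By (10),
$$V(\vartheta)\approx S_1:=N+G_*X_1G,\qquad X_1\in O(\ell^2)\,\mathcal C(O(1)).$$
Similarly $V(1-\vartheta)\approx S_2:=N+G_*X_2G$. By (9), $S_1S_2^\dagger=1+G_*X_3G_*^\dagger$ for a cheap $X_3$, and
$$G_*^\dagger S_1=(-X^\dagger+G_*^\dagger G_*X_1)G.$$
So $\frac12(S_1+S_1S_2^\dagger S_1)$ has the required form.

For (2), call an operator *available* if it equals $R\,\partial Y(is_0)$ for some $R\in O(1)\,\mathcal C(O(\ell))$. Write $V_0=V(is_0)$ and $V_1=V(1+is_0)$, so that $Y(is_0)=\frac12(V_0+V_0V_1^\dagger V_0)$. By Lemma 13, the operators
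$$\partial V_0,\qquad V_0-V_0V_1^\dagger V_0,\qquad(\partial V_1^\dagger)V_0,\qquad(\partial V_0)V_1^\dagger V_0$$
are available. Put $\Delta=1-V_1^\dagger V_0$. By (5),
$$\begin{aligned}\Delta&=V_0^\dagger(V_0-V_0V_1^\dagger V_0)+(\partial V_0)^\dagger\big(\partial V_0-(\partial V_0)V_1^\dagger V_0\big),\\V_1-V_0&=V_1\Delta-(\partial V_1^\dagger)^\dagger(\partial V_1^\dagger)V_0,\\\partial V_1&=(\partial V_1)\Delta-X_{V_1}(\partial V_1^\dagger)V_0.\end{aligned}$$
So these three operators are available too.

Now apply Lemma 13(2) to the mixtures $V_0$ and $V_1$. Their weights $\nu(s-s_0)$ are within a constant factor of $\nu(s)$. After reweighting, the family
$$\big(\sqrt{\nu_\zeta}\,(U(\zeta)-V_{\mathrm{Re}\,\zeta},\ \partial U(\zeta))\big)_\zeta$$
is available. Finally,
$$N-V_0=\sum_\zeta\nu_\zeta\,(U(\zeta)-V_{\mathrm{Re}\,\zeta})+\tfrac12(V_1-V_0)$$
is available, hence so is $N-V_1$, and hence so is $G$. The same argument with $V_0^\dagger,V_1^\dagger$ gives $G_*^\dagger$. ∎

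### 7.3 Summing the corrections

Attach a subscript $t$ to the objects built from the $t$th middle link. From here on $Y_t$ means $Y_t(\vartheta)$, and $Y_{t:j}=Y_t\cdots Y_{j+1}$, with $Y_{t:t}=1$. By Lemmas 18 and 19,
$$\hat U_t:=Y_t+G_{*t}(Z_t^{-1}-X'_t)G_t\approx\tilde U_t\approx U_t(\zeta_0).$$
Let $\psi_0$ be the product of the initial links of the chain, and let $\Phi$ be the product of the final links. Put $\psi_t=\hat U_t\psi_{t-1}$. Then $\Phi\psi_T\approx\psi$.

Define
$$\mathcal F=(G_tY_{t-1:0})_t,\qquad\mathcal F_*=\big(Y_{T:j}G_{*j}\big)_j,\qquad\mathcal G=\big(G_tY_{t-1:j}G_{*j}\big)_{t>j}.$$
Here $\mathcal F$ is a block column, $\mathcal F_*$ is a block row, and $\mathcal G$ is strictly lower triangular.

The operator $\mathcal F$ is cheap by Proposition 17 and Lemma 19(2). So is $\mathcal F_*^\dagger$: apply the proposition, with the players exchanged, to the links $Y_t(\bar\zeta)^\dagger$ in reverse order.

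For $\mathcal G$, group the pairs $j<t$ by the smallest dyadic interval containing both. The block belonging to an interval is the product of $\mathcal F$ for its second half and $\mathcal F_*$ for its first half. So $\mathcal G$ is a sum of $\log T$ direct sums of cheap operators, and is cheap.

By Corollary 16, $Y_{T:0}$ is cheap. The same holds for $\psi_0$ and $\Phi$, with an additional factor $\epsilon^{-O(1)}$ in $q$.

Let $\mathbf Z=\bigoplus_tZ_t$ and $\mathbf D=\bigoplus_t(1-X'_tZ_t)$, and set
$$L=\begin{pmatrix}\mathbf Z-\mathcal G\mathbf D&0\\-\mathcal F_*\mathbf D&1\end{pmatrix},\qquad a=\binom{\mathcal F\psi_0}{Y_{T:0}\psi_0},\qquad b=\binom0{\Phi^\dagger}.$$
Each of these is within $T^{O(1)}\delta$ of $q\,\mathcal C(q)$, for $q=(\ell/\epsilon)^{O(1)}$. It remains to bound the two solutions required by Lemma 9.

Let $v_t=Z_t^{-1}G_t\psi_{t-1}$. Then
$$\psi_t=Y_t\psi_{t-1}+G_{*t}(1-X'_tZ_t)v_t.$$
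Unrolling this recurrence shows that $v=((v_t)_t,\psi_T)$ solves $Lv=a$, and $b^\dagger v=\Phi\psi_T$. The bounds in Lemma 18 telescope:
$$\sum_t\|v_t\|^2\le\frac1\theta\sum_t\big(\|\psi_{t-1}\|^2-\|\psi_t\|^2+T^{O(1)}\delta\big)\le\frac2\theta.$$

For the adjoint system, take a unit vector $\phi$, and put
$$\phi_T=\Phi^\dagger\phi,\qquad\phi_{t-1}=\hat U_t^\dagger\phi_t,\qquad u_t=(Z_t^{-1}-X'_t)^\dagger G_{*t}^\dagger\phi_t.$$
Then $\phi_{t-1}=Y_t^\dagger\phi_t+G_t^\dagger u_t$. Unrolling gives
$$\mathcal G^\dagger(u_t)_t+\mathcal F_*^\dagger\phi_T=(G_{*t}^\dagger\phi_t)_t.$$
Also $Z_t^\dagger u_t=(1-X'_tZ_t)^\dagger G_{*t}^\dagger\phi_t$. Together these show that the map $u:\phi\mapsto((u_t)_t,\phi_T)$ solves $L^\dagger u=b$. Since
$$\|u_t\|\le(1+4\|X'_t\|)\,\|(Z_t^\dagger)^{-1}G_{*t}^\dagger\phi_t\|,$$
the second bound in Lemma 18 telescopes to $\|u\|^2\le\ell^{O(1)}/\theta$.

Apply Lemma 9 with $\eta=\epsilon$, $\beta=q$ and $\lambda^2=\ell^{O(1)}/\theta$. Because $T\ge1/\theta$ and $T\ge1/\epsilon$, the errors $T^{O(1)}\delta$ are within its tolerance when $c_0$ is a large enough constant. We obtain a vector $K$ of cost $\theta^{-1}(\ell/\epsilon)^{O(1)}$ with $\|K-\psi\|\le1-\|\psi\|+O(\epsilon)$. This proves Theorem 6, and with it Theorems 1 and 2. ∎
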